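# Torsion, entropy and volume

Claude

*Autonomous unpublished manuscript*

**Abstract:** The main results of this paper are the following.

- The Kojima–McShane inequality is extended from dimension three to every odd dimension. If a hyperbolic manifold of finite volume fibres smoothly over the circle, its volume is at most a dimensional constant times the simplicial volume of the fibre times the entropy of the monodromy.
- In each odd dimension at least five, only finitely many hyperbolic manifolds fibre with normalized entropy below a given bound.
- The $L_2$-torsion of any smooth mapping torus is bounded by the entropy of the monodromy times the $L_2$-Betti numbers of the fibre. The fibre need not be of determinant class.

**Table of contents**

0. Introduction
1. Operators and complexes
2. Torsion and entropy
3. The $L_2$-Betti numbers of the fibre
4. Proofs of the volume inequalities

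## 0. Introduction

### 0.1 Summary of the results

Let $F$ be a compact, connected, oriented smooth manifold, possibly with boundary. Let $f$ be an orientation preserving diffeomorphism of $F$ and $M$ its mapping torus. Denote by $h(g)$ the topological entropy of a map $g$, and put
$$h^\infty(f):=\inf\{h(g)\mid g:F\to F \text{ is } C^\infty \text{ and homotopic to } f\}\le h(f).$$
Let $\|F\|$ be the simplicial volume of $(F,\partial F)$ and $b_q^{(2)}(F)$ the $L_2$-Betti numbers of its universal cover.

We call $M$ *hyperbolic* if it is diffeomorphic to a complete hyperbolic manifold $X$ of finite volume with open horoball neighbourhoods of the cusps, if any, removed. In that case $\operatorname{vol}M:=\operatorname{vol}X$.

For hyperbolic $M$ of dimension three, Kojima and McShane [KM] proved
$$\operatorname{vol}M\le 3\pi\,|\chi(F)|\,h(f).\tag{0.1}$$
Their proof uses quasi-Fuchsian manifolds and renormalized volume, and is specific to that dimension. Fibred hyperbolic manifolds with cusps are now known in dimension five [IMM] and dimension seven [Gu]. Han [Ha] deduced from (0.1) a relation between entropy and Lipschitz constants, and asked whether it persists in higher dimensions.

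**Theorem 0.1.** *For each $n\ge1$ there is a constant $C_n$ with the following property. If the mapping torus $M$ is hyperbolic of dimension $2n+1$, then*
$$\operatorname{vol}M\le C_n\,\|F\|\,h^\infty(f).\tag{0.2}$$
*Moreover, with $c_n>0$ the constant in (0.5) below,*
$$\operatorname{vol}M\le \frac{h(f)}{2c_n}\sum_{q\equiv n\ (2)}b_q^{(2)}(F).\tag{0.3}$$

For $n=1$, inequality (0.3) is (0.1), with the same constant. For $n=2$ it reads
$$\operatorname{vol}M\le \frac{45\pi^2}{62}\,b_2^{(2)}(F)\,h(f).$$
If $F$ satisfies the Singer conjecture, the sum in (0.3) equals $|\chi(F)|$ (cf. [Ch] for this question). Inequality (0.2) needs no such hypothesis.

**Corollary 0.2.** *Let $M$ be a hyperbolic mapping torus of dimension $2n+1$.*

*(i) The normalized entropy $\|F\|h^\infty(f)$ has a positive lower bound depending only on $n$.*

*(ii) If $n\ge2$ and $L>0$, only finitely many such $M$, up to isometry, have a fibration with $\|F\|h^\infty(f)\le L$.*

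*(iii) Every closed one-form $\omega$ on $X$ representing the class of the fibration satisfies $\operatorname{vol}M\le C_n h^\infty(f)\int_X|\omega|$. In particular $h^\infty(f)\sup|\omega|\ge 1/C_n$.*

Statement (i) is the analogue of Penner's bound [Pe]. Statement (ii) is the analogue of the finiteness theorem of Farb, Leininger and Margalit [FLM], but no Dehn filling occurs in it. Statement (iii) gives a relation of Han's type in all dimensions, for smooth monodromy.

These geometric statements are obtained from an estimate for the $L_2$-torsion $\tau(M)$, valid for every fundamental group.

**Theorem 0.3.** *For every mapping torus $M$ as above and $p\in\{0,1\}$,*
$$(-1)^p\,\tau(M)\le \min\Big\{h^\infty(f),\ \tfrac12h(f)\Big\}\sum_{q\equiv p\ (2)}b_q^{(2)}(F).$$
*In particular $\tau(M)=0$ if $h^\infty(f)=0$.*

Burghelea, Friedlander and Kappeler [BFK] extended the equality of analytic and Reidemeister $L_2$-torsion to non-unitary representations. With their theorem the same method gives a second inequality, in which smoothness plays no role. For a continuous map $g$ homotopic to $f$, let $\ell(g)$ be the maximal asymptotic hyperbolic speed of its orbits, defined in (0.4).

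**Theorem 0.4.** *There is a constant $C'_n$ such that, if $M$ is a closed hyperbolic mapping torus of dimension $2n+1$, then $\operatorname{vol}M\le C'_n\|F\|\,\ell(g)$ for every continuous $g$ homotopic to $f$.*

Two questions remain open here. We do not prove (0.2) with the entropy of a merely continuous representative of $f$. We also do not settle the determinant class conjecture mentioned in [BFK, subsection 5.1]; for mapping tori we are able to avoid it.

### 0.2 Definitions and outline of the paper

*Lifts:* Let $\Gamma=\pi_1(M)$ and let $\varphi:\Gamma\to\mathbb Z$ be the class of the fibration. Denote by $\hat F$ the preimage of $F$ in the universal cover of $M$. Its components are universal covers of $F$, indexed by $\mathbb Z$, and $\gamma\in\Gamma$ raises the index by $\varphi(\gamma)$.

The time-one map of the suspension flow is a $\Gamma$-equivariant lift $\hat f:\hat F\to\hat F$ of $f$ which raises the index by one. A homotopy from $f$ to $g$ determines an equivariant lift $\hat g$; we fix any such homotopy. For closed hyperbolic $M$, with $d$ the hyperbolic distance, set
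$$D_k:=\max_{x\in\hat F}d(x,\hat g^kx),\qquad \ell(g):=\lim_{k\to\infty}D_k/k.\tag{0.4}$$
The limit exists because $D_k$ is subadditive.

*Coefficients:* Let $\sigma$ be a representation of $\Gamma$ on a finite dimensional Hermitian space $V$ with $|\det\sigma|=1$. Then $\mathcal W=l_2(\Gamma)\otimes V$ is a Hilbert module of finite type over the von Neumann algebra of $\Gamma$. The group acts on it by the left regular representation tensored with $\sigma$.

For a finite, free, based chain complex $C$ over $\mathbb R\Gamma$ put $C^\sigma:=\mathcal W\otimes_{\mathbb R\Gamma}C$, where $w\cdot\gamma:=\gamma^{-1}w$. Dimensions, traces and determinants of such modules and their operators are taken in the von Neumann sense.

*Torsion:* Let $C$ be the cellular chain complex of the universal cover of $M$. Let $\det'\partial_q$ be the Fuglede–Kadison determinant of $|\partial_q|$ on the orthogonal complement of its kernel in $C_q^\sigma$. The complex is *of determinant class* if all these numbers are positive. If in addition its reduced homology vanishes, put
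$$\tau(M;\sigma):=-\sum_q(-1)^q\log{\det}'\partial_q .$$
This is a simple homotopy invariant. We write $\tau(M)$ when $\sigma$ is trivial of rank one.

By Lück–Schick [LS] and Hess–Schick [HS], a hyperbolic $M$ of dimension $2n+1$, with or without cusps, satisfies
$$(-1)^n\tau(M)=c_n\operatorname{vol}M,\qquad c_n>0,\quad c_1=\frac1{6\pi},\quad c_2=\frac{31}{45\pi^2}.\tag{0.5}$$
In the closed case the passage from analytic to combinatorial torsion is the theorem of [BFKM].

*Outline:* The proof of Theorem 0.1 rests on (0.5) and three statements.

(A) The torsion is an alternating sum of logarithmic integrals over the spectrum of the monodromy on the reduced $L_2$-homology of $F$ (section 1).

(B) This spectrum lies in the disc of radius $\exp h^\infty(f)$ (section 2).

(C) In the hyperbolic case, the dimension of this homology is at most a constant times $\|F\|$ (section 3).

*Earlier work:* In dimension three, Dubois, Friedl and Lück [DFL] related entropy to the $L_2$-Alexander torsion. Their result, together with Liu's convexity theorem [Li], already yields (0.1). Steps (A) and (B) generalize that route, with Yomdin's theorem in place of surface theory. Clay [Cl] used Brown measures in the same way for free-by-cyclic groups, and Fried [Fr] studied entropy bounds from twisted cohomology. Step (C) combines a nerve argument in the style of Gromov with the degree count behind McMullen's inequality between the Alexander and Thurston norms [Mc].

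## 1. Operators and complexes

### 1.1 Operators

Let $S$ be a bounded module endomorphism of a Hilbert module of finite type. We use the Fuglede–Kadison determinant in the form
$$\log\det S=\inf_{\varepsilon>0}\tfrac12\operatorname{Tr}\log(S^*S+\varepsilon)\in[-\infty,\infty).$$
It is multiplicative, and $\det S^*=\det S$. If $\det S>0$, then $S$ is injective with dense range. We need three further properties, the first two of which are proved in [Br].

(D1) There is a measure $\mu_S$ on the spectrum of $S$, the *Brown measure*, with total mass the dimension of the module, such that $\log\det(S-w)=\int\log|\lambda-w|\,d\mu_S(\lambda)$ for all $w\in\mathbb C$.

(D2) If $S$ preserves a closed submodule, then $\det S$ is the product of its determinants on the submodule and on the quotient.

(D3) If $S_j\to S$ strongly and $\sup\|S_j\|<\infty$, then $\det S\ge\limsup\det S_j$.

For (D3), note that the traces of all polynomials in $S_j^*S_j$ converge. Hence each term in the infimum defining $\log\det$ is continuous along the sequence.

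Jensen's formula and (D1) give
$$\int_{|z|=1}\log\det(1-zS)\,dz=\int\log^+|\lambda|\,d\mu_S(\lambda),\tag{1.1}$$
where $dz$ is normalized Haar measure.

The next lemma replaces the determinant class hypothesis on the fibre. It is probably known to specialists.

**Lemma 1.1.** *Let $S,T,D$ be bounded module operators with $DS=TD$. If $D$ is injective and has dense range, then $\det S=\det T$.*

**Proof.** By the polar decomposition we may assume that $D$ is positive and that all three operators act on the same module. Put $D_\varepsilon=(D^2+\varepsilon)^{1/2}$ and $S_\varepsilon=D_\varepsilon SD_\varepsilon^{-1}$. Then $\det S_\varepsilon=\det S$.

With $c=\max(\|S\|,\|T\|)$ we have
$$\|S_\varepsilon D_\varepsilon x\|^2=\|TDx\|^2+\varepsilon\|Sx\|^2\le c^2\|D_\varepsilon x\|^2,$$
so $\|S_\varepsilon\|\le c$. Furthermore
$$(S_\varepsilon-T)Dx=S_\varepsilon(D-D_\varepsilon)x+(D_\varepsilon-D)Sx\longrightarrow0\qquad(\varepsilon\to0).$$
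As $D$ has dense range, $S_\varepsilon\to T$ strongly, and (D3) gives $\det T\ge\det S$. The same argument applied to $DT^*=S^*D$ gives the opposite inequality. ∎

### 1.2 Complexes

Fix a smooth triangulation of $F$. Let $E$ be the real simplicial chain complex of $\hat F$, with an $\mathbb R\Gamma$-basis consisting of simplices in the component of index zero.

A cellular approximation of $\hat f$ induces a chain map $G:E\to E$ whose matrix entries are supported on $\varphi^{-1}(1)$. Let $H_q$ be the operator induced by $G$ on the reduced homology of $E^\sigma$ in degree $q$. It is invertible and depends only on the equivariant homotopy class of $\hat f$. Put $\mu_q:=\mu_{H_q}$.

For trivial $\sigma$ the mass of $\mu_q$ is $b_q^{(2)}(F)$, because $E$ is induced from $\pi_1(F)$.

**Proposition 1.2.** *The complex of $M$ with coefficients in $\mathcal W$ is of determinant class, its reduced homology vanishes, and*
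$$\tau(M;\sigma)=\sum_q(-1)^q\int\log^+|\lambda|\,d\mu_q=\frac12\sum_q(-1)^q\int\big|\log|\lambda|\big|\,d\mu_q.\tag{1.2}$$

**Proof.** *Step 1.* For $|z|=1$ let $U_z$ be the unitary operator which multiplies $\delta_\gamma\otimes v\in\mathcal W$ by $z^{-\varphi(\gamma)}$. Conjugation by $U_z$ is a trace preserving automorphism of the algebra of module endomorphisms of $E_q^\sigma$, and it sends $G_q$ to $zG_q$. Hence $\det(1-zG_q)$ is independent of $z$. By (1.1) it is at least $1$.

*Step 2.* The manifold $M$ is simple homotopy equivalent to the mapping torus of the cellular approximation of $f$. The chain complex of the universal cover of the latter is the mapping cone of $1-G$.

Filter this cone by the skeleta of $F$. The successive quotients are the two-term complexes $1-G_q:E_q^\sigma\to E_q^\sigma$ in degrees $q+1$ and $q$. By Step 1 each is of determinant class and has no reduced homology. Both properties pass to based extensions, and torsion is additive in such extensions [Lü2, Theorem 3.35(1)]. This proves the first two assertions and gives
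$$\tau(M;\sigma)=\sum_q(-1)^q\log\det(1-zG_q)\qquad(|z|=1).\tag{1.3}$$

*Step 3.* Let $Z_q$ be the cycles of $E^\sigma$ and $\bar B_q$ the closure of the boundaries. The differential induces an injective map $E_q^\sigma/Z_q\to\bar B_{q-1}$ with dense range which commutes with $G$. Let $a_q(z)$ be the logarithm of the determinant of $1-zG$ on $\bar B_q$. By (D2) and Lemma 1.1,
$$\log\det(1-zG_q)=a_q(z)+\log\det(1-zH_q)+a_{q-1}(z).$$
The left side is finite, so all three terms on the right are finite. The terms $a_q$ therefore cancel in (1.3). Averaging over $z$ and using (1.1) gives the first equality in (1.2).

*Step 4.* The manifold $M$ is also the mapping torus of $f^{-1}$, with lift $\hat f^{-1}$. By multiplicativity and (D1),
$$\log\det(1-zH_q^{-1})=\int\log|1-z/\lambda|\,d\mu_q.$$
Steps 1–3 for $f^{-1}$ thus give $\tau(M;\sigma)=\sum_q(-1)^q\int\log^+|\lambda^{-1}|\,d\mu_q$. The mean of the two expressions for $\tau(M;\sigma)$ is the last member of (1.2). ∎

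## 2. Torsion and entropy

### 2.1 Chain maps from Whitney forms

Choose a smooth partition of unity $(\psi_v)$ on $F$ subordinate to the open stars of the vertices, and lift it to $\hat F$. The Whitney form of an oriented simplex $e=[v_0,\dots,v_q]$ of $\hat F$ is
$$w(e)=q!\sum_j(-1)^j\psi_{v_j}\,d\psi_{v_0}\wedge\dots\wedge\widehat{d\psi_{v_j}}\wedge\dots\wedge d\psi_{v_q}.$$
These forms are smooth and uniformly bounded, and their supports overlap boundedly. The support of $w(e)$ lies in the star of each vertex of $e$. The assignment $e\mapsto w(e)$ takes the simplicial coboundary to $d$, and $\int_{e'}w(e)=\delta_{ee'}$ (cf. [Do]).

By Stokes' theorem,
$$R(c):=\sum_e\Big(\int_c w(e)\Big)e$$
is an equivariant chain map from the smooth singular chains of $\hat F$ to $E$. Let $\iota$ be the inclusion of $E$ in the smooth singular chains, defined by an ordering of the vertices of $F$. It is a quasi-isomorphism of free $\mathbb R\Gamma$-complexes, hence a chain homotopy equivalence. Since $R\iota=\mathrm{id}$, the map $R$ is a homotopy inverse.

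Consequently, if $a:\hat F\to\hat F$ is smooth, equivariant and equivariantly homotopic to $\hat f^k$, then $A:=R\,a_\#\,\iota$ is chain homotopic to $G^k$. In degree $q$ write
$$Ae_i=\sum_{j,\gamma}a_{ij\gamma}\,\gamma e_j,\qquad a_{ij\gamma}=\int_{a\circ e_i}w(\gamma e_j).$$
Passing to reduced homology does not increase the operator norm. Therefore
$$\|H_q^k\|\le\sum_{i,j,\gamma}|a_{ij\gamma}|\,\|\sigma(\gamma^{-1})\|.\tag{2.1}$$

### 2.2 Proof of Theorem 0.3

For a self-map $g$ of a metric space, let $B_k(x,\varepsilon)$ be the set of $y$ with $d(g^jx,g^jy)\le\varepsilon$ for $0\le j\le k$. We use Yomdin's theorem on local volume growth ([Yo]; cf. also [Gr]). Volumes are counted with multiplicity.

(Y) *Let $g$ be a $C^\infty$ self-map of a closed Riemannian manifold, $e$ a $C^\infty$ singular $q$-simplex, and $\delta>0$. There exist $\varepsilon,C>0$ such that, for all $x$ and $k$, the restriction of $g^k\circ e$ to $e^{-1}(B_k(x,\varepsilon))$ has $q$-volume at most $C\exp(\delta k)$.*

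**Proposition 2.1.** *For trivial $\sigma$, the spectral radius of $H_q$ is at most $\exp h^\infty(f)$.*

**Proof.** Let $g$ be smooth and homotopic to $f$. If $\partial F\ne\emptyset$, extend $g$ to a smooth self-map of the double of $F$, so that (Y) applies.

Fix $\delta>0$ and choose $\varepsilon$ so that (Y) holds for all simplices of the triangulation. Since $g(F)\subset F$, the definition of entropy provides a cover of $F$ by $O(\exp((h(g)+\delta)k))$ sets $B_k(x,\varepsilon)$ with $x\in F$. Here $h(g)$ is the entropy on $F$, not on the double. Hence
$$\operatorname{vol}_q(g^k\circ e_i)=O\big(\exp((h(g)+2\delta)k)\big).$$

Apply (2.1) with $a=\hat g^k$. The Whitney forms are bounded and have boundedly overlapping supports, so
$$\|H_q^k\|\le C\sum_i\operatorname{vol}_q(g^k\circ e_i)$$
with $C$ independent of $k$. Take $k$-th roots, let $k\to\infty$ and $\delta\to0$, and pass to the infimum over $g$. ∎

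**Proof of Theorem 0.3.** All integrals in (1.2) are nonnegative. To bound $(-1)^p\tau(M)$ from above we may therefore discard the terms with $q\not\equiv p$.

By Proposition 2.1, $\log^+|\lambda|\le h^\infty(f)$ on the support of $\mu_q$. The first formula in (1.2) gives the bound involving $h^\infty(f)$.

Now apply Proposition 2.1 to both $f$ and $f^{-1}$. As $h(f^{-1})=h(f)$, we get $|\log|\lambda||\le h(f)$ on the support of $\mu_q$. The second formula in (1.2) gives the bound involving $h(f)/2$. ∎

## 3. The $L_2$-Betti numbers of the fibre

In this section $M\subset X$ is hyperbolic of dimension $2n+1$, and $U$ is the open $3$-neighbourhood of $M$ in $X$. The inclusions $M\subset U\subset X$ are homotopy equivalences, so $\varphi$ is a cohomology class on each of these spaces.

**Proposition 3.1.** *There is a constant $K_n$ such that every closed real current $Z$ of degree one on $U$ which represents $\varphi$ satisfies*
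$$b_q^{(2)}(F)\le K_n\operatorname{Mass}(Z)\qquad\text{for all }q.$$

**Proof.** We may assume that the mass is finite. Let $t$ generate the deck group of the infinite cyclic cover of $U$ defined by $\varphi$. On this cover the lift of $Z$ equals $du$ for a distribution $u$ with $u\circ t=u+1$. Since $du$ is a measure, $u$ is a function of locally bounded variation.

*Step 1: Nerves of bounded degree.* The group $\Gamma$ is finitely generated and linear, hence residually finite. Choose a decreasing sequence of normal subgroups $\Gamma_i$ of finite index $d_i$ with trivial intersection. Let $X_i$ be the corresponding covers, and let $F_i\subset M_i\subset X_i$ be the preimages of $F$ and $M$.

Since $M$ is compact, for large $i$ the injectivity radius of $X_i$ exceeds $10$ at every point of $M_i$. Fix such an $i$.

Choose a maximal $1$-separated set $P\subset M_i$. The open unit balls centred in $P$ cover $M_i$, and their nonempty intersections are convex. Let $O$ be their union and $L$ their nerve.

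By volume comparison there is $\nu=\nu(n)$ such that any point of $X_i$ is within distance $3$ of at most $\nu$ points of $P$. Thus each vertex of $L$ lies on at most $\nu$ edges, and each edge lies in at most $2^\nu$ simplices.

*Step 2: An integral cocycle of small norm.* Pull the infinite cyclic cover of $X$ back to $X_i$; the result may be disconnected. Let $\bar M_i\subset\bar O\subset\bar X_i$ be the resulting $\mathbb Z$-covers and $\bar L$ the nerve of the lifted balls. Then $\bar L/\mathbb Z=L$.

For a vertex $x$ of $\bar L$ let $m(x)$ be the mean of the pulled back function $u$ over the unit ball at $x$. Then $m(tx)=m(x)+1$. If $x$ and $y$ are adjacent, both unit balls lie in $B(x,3)$. The $L_1$ Poincaré inequality on a hyperbolic ball of radius $3$ gives
$$|m(x)-m(y)|\le\kappa\,|du|\big(B(x,3)\big),\qquad \kappa=\kappa(n).$$
Summing over the edges of $L$, we obtain
$$\sum_{[x,y]}|m(x)-m(y)|\le\kappa\nu^2d_i\operatorname{Mass}(Z).$$

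For real $a,b$ one has $\int_0^1\big|\lfloor a+\theta\rfloor-\lfloor b+\theta\rfloor\big|\,d\theta=|a-b|$. Hence for some $\theta$ the integer valued function $r(x):=\lfloor m(x)+\theta\rfloor$ satisfies the same summed estimate. It also satisfies $r(tx)=r(x)+1$.

For a simplex $s$ of $L$, let $\operatorname{osc}(s)$ be the difference between the largest and smallest values of $r$ on a lift of $s$. When nonzero, it is attained on an edge of $s$. Therefore
$$\sum_s\operatorname{osc}(s)\le K_n\,d_i\operatorname{Mass}(Z),\qquad K_n:=2^\nu\nu^2\kappa.\tag{3.1}$$

*Step 3: Degrees of minors.* The rational chain complex of $\bar L$ is free over the principal ideal domain $\Lambda=\mathbb Q[t^{\pm1}]$. As a basis take the lifts of simplices on which the minimum of $r$ is zero. The column of $\partial_{q+1}$ belonging to $s$ then consists of polynomials in $t$ of degree at most $\operatorname{osc}(s)$. Every minor of $\partial_{q+1}$ is thus a polynomial of degree at most $\sum_s\operatorname{osc}(s)$.

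The $\Lambda$-torsion submodule of $H_q(\bar L;\mathbb Q)$ coincides with that of $\operatorname{coker}\partial_{q+1}$. By the Smith normal form, its order is the greatest common divisor of the nonzero minors of maximal size. Its dimension over $\mathbb Q$ is therefore at most $\sum_s\operatorname{osc}(s)$.

The inclusion $\bar M_i\subset\bar X_i$ is a homotopy equivalence and factors through $\bar O$. Hence $H_q(\bar M_i;\mathbb Q)$ embeds as a $\Lambda$-module in $H_q(\bar O;\mathbb Q)\cong H_q(\bar L;\mathbb Q)$. Since $\bar M_i\cong F_i\times\mathbb R$, this module is finite dimensional over $\mathbb Q$, and so it is torsion. By (3.1),
$$b_q(F_i)\le K_n\,d_i\operatorname{Mass}(Z).$$

*Step 4: Passage to the limit.* The cover $F_i\to F$ has degree $d_i$, and each of its components corresponds to the subgroup $\pi_1(F)\cap\Gamma_i$. These subgroups are normal, of finite index, nested, and have trivial intersection. Lück's approximation theorem [Lü1] gives $b_q(F_i)/d_i\to b_q^{(2)}(F)$. ∎

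Let $v_{2n}<\infty$ be the supremum of the volumes of geodesic $2n$-simplices in hyperbolic space.

**Corollary 3.2.** *For all $q$ one has $b_q^{(2)}(F)\le K_nv_{2n}\|F\|$.*

**Proof.** Let $Y\subset X\setminus U$ be the union of closed horoball neighbourhoods of the cusps; it is empty if $M$ is closed. Stretching a collar of $\partial M$ deforms the inclusion of $F$ into a map $(F,\partial F)\to(X,Y)$.

Push a real relative fundamental cycle $\sum a_js_j$ of $F$ forward by this map, and straighten its simplices. Horoballs are convex, so the boundary of the straightened chain still lies in $Y$ and its relative homology class is unchanged.

Integration over this chain defines a closed current of degree one on $U$. Up to sign it represents the dual of $[F]$, which is $\varphi$. Its mass is at most $v_{2n}\sum|a_j|$. Apply Proposition 3.1 and take the infimum over all fundamental cycles. ∎

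## 4. Proofs of the volume inequalities

### 4.1 Proof of Theorem 0.1 and Corollary 0.2

Combining (0.5) with Theorem 0.3 for $p\equiv n$ gives
$$c_n\operatorname{vol}M\le\min\Big\{h^\infty(f),\ \tfrac12h(f)\Big\}\sum_{q\equiv n\ (2)}b_q^{(2)}(F).\tag{4.1}$$
This contains (0.3). The sum has at most $n+1$ terms, so Corollary 3.2 yields (0.2) with
$$C_n:=(n+1)K_n\max(1,v_{2n})/c_n .$$
The forms of (0.3) stated for $n=1,2$ follow from $b_0^{(2)}(F)=b_{2n}^{(2)}(F)=0$. These hold because $\pi_1(F)$ is infinite.

By the Margulis lemma, volumes of hyperbolic manifolds of a fixed dimension have a positive lower bound. This proves Corollary 0.2(i). By Wang's theorem [Wa], in each dimension at least four only finitely many complete hyperbolic manifolds have volume below a given number. This proves (ii). For (iii), apply Proposition 3.1 to $Z=\omega|_U$ and insert the result in (4.1). ∎

### 4.2 Proof of Theorem 0.4

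Now $M$ is closed and $\Gamma\subset SO_0(2n+1,1)$. Let $\pi_m$ be the irreducible finite dimensional representation of this Lie group with highest weight $(m,\dots,m)$, acting on $V_m$.

Give $V_m$ an admissible inner product at a point $o$ of hyperbolic space. This means that the stabilizer of $o$ acts unitarily and that transvections through $o$ act by positive operators. A unit speed transvection has weights in $[-m,m]$, so the Cartan decomposition gives
$$\|\pi_m(\gamma)\|\le\exp\big(m\,d(o,\gamma o)\big).\tag{4.2}$$

Put $\sigma_m(\gamma):=\pi_m(\gamma^{-1})^*$. The chain complex of $M$ twisted by $\sigma_m$ is adjoint to the cochain complex twisted by $\pi_m$. We use three known results.

(a) [BFK, Theorem 0.1 and (2.15)]. Let a flat bundle of Hilbert modules of finite type over a closed odd dimensional manifold be of determinant class. If parallel transport preserves the Fuglede–Kadison volume of its Hermitian structure, then its analytic and Reidemeister torsions agree. Indeed, the auxiliary Hermitian structure in that theorem can be chosen with the same volume, and both anomaly terms vanish.

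(b) [MP]. The analytic $L_2$-torsion of $M$ with coefficients in $\pi_m$, for the admissible Hermitian structure, satisfies
$$|\log T_{an}|=(\alpha_n+o(1))\,m\dim V_m\cdot\operatorname{vol}M\qquad(m\to\infty),$$
where $\alpha_n>0$ depends only on $n$.

(c) [BJ]. For a finite complex with sofic fundamental group, twisting by a complex representation of dimension $r$ multiplies all $L_2$-Betti numbers by $r$.

The determinant class hypothesis in (a) holds by Proposition 1.2. The volume hypothesis holds because $\det\pi_m=1$. Thus (a) and (b) give
$$\lim_{m\to\infty}\frac{|\tau(M;\sigma_m)|}{m\dim V_m}=\alpha_n\operatorname{vol}M.\tag{4.3}$$
The group $\pi_1(F)$ is residually finite, hence sofic. By (c), the measure $\mu_q$ associated with $\sigma_m$ has mass $\dim V_m\cdot b_q^{(2)}(F)$.

Fix $k$. Choose a smooth equivariant map $a:\hat F\to\hat F$ which is equivariantly homotopic to $\hat g^k$ and within hyperbolic distance $1$ of it. A coefficient $a_{ij\gamma}$ in (2.1) vanishes unless $a(e_i)$ meets the star of a vertex of $\gamma e_j$. In that case $d(o,\gamma o)\le D_k+c$, where $c$ depends only on $o$, the triangulation and the chosen basis.

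By (2.1) and (4.2),
$$\|H_q^k\|\le A_k\exp\big(m(D_k+c)\big),$$
with $A_k\ge1$ independent of $m$. This bounds the spectral radius of $H_q$, and (1.2) gives
$$|\tau(M;\sigma_m)|\le\dim V_m\cdot\frac{\log A_k+m(D_k+c)}{k}\sum_q b_q^{(2)}(F).$$

Divide by $m\dim V_m$ and let $m\to\infty$. The constant $A_k$ disappears, which is why no regularity of $g$ is needed. Then let $k\to\infty$. By (4.3) and Corollary 3.2,
$$\alpha_n\operatorname{vol}M\le\ell(g)\sum_qb_q^{(2)}(F)\le(2n+1)K_nv_{2n}\,\|F\|\,\ell(g).\qquad∎$$

## Bibliography

[BFK] D. Burghelea, L. Friedlander, T. Kappeler: "Relative torsion", arXiv preprint, 1999.

[BFKM] D. Burghelea, L. Friedlander, T. Kappeler, P. McDonald: "Analytic and Reidemeister torsion for representations in finite type Hilbert modules", GAFA 6 (1996).

[BJ] J. Boschheidgen, A. Jaikin-Zapirain: "Twisted $L^2$-Betti numbers of sofic groups", arXiv preprint, 2022.

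[Br] L. G. Brown: "Lidskii's theorem in the type II case", Pitman Res. Notes Math. 123 (1986).

[Ch] J. G. Chen: "On a twisted Singer conjecture", arXiv:2607.25615.

[Cl] M. Clay: "Chain flaring and $L^2$-torsion of free-by-cyclic groups", arXiv preprint.

[DFL] J. Dubois, S. Friedl, W. Lück: "The $L^2$-Alexander torsion of 3-manifolds", J. Topol. 9 (2016).

[Do] J. Dodziuk: "De Rham–Hodge theory for $L^2$-cohomology of infinite coverings", Topology 16 (1977).

[FLM] B. Farb, C. Leininger, D. Margalit: "Small dilatation pseudo-Anosov homeomorphisms and 3-manifolds", Adv. Math. 228 (2011).

[Fr] D. Fried: "Entropy and twisted cohomology", Topology 25 (1986).

[Gr] M. Gromov: "Entropy, homology and semialgebraic geometry", Séminaire Bourbaki, Astérisque 145–146 (1987).

[Gu] L. Guo: "Infinitely many commensurability classes of hyperbolic 7-manifolds that fiber over the circle", arXiv:2611.30871.

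[Ha] X. H. Han: "Thurston norms, $L^2$-norms, geodesic laminations, and Lipschitz maps", arXiv:2310.18093.

[HS] E. Hess, T. Schick: "$L^2$-torsion of hyperbolic manifolds", Manuscripta Math. 97 (1998).

[IMM] G. Italiano, B. Martelli, M. Migliorini: "Hyperbolic 5-manifolds that fiber over $S^1$", Invent. Math. 231 (2023).

[KM] S. Kojima, G. McShane: "Normalized entropy versus volume for pseudo-Anosovs", Geom. Topol. 22 (2018).

[Li] Y. Liu: "Degree of $L^2$-Alexander torsion for 3-manifolds", Invent. Math. 207 (2017).

[LS] W. Lück, T. Schick: "$L^2$-torsion of hyperbolic manifolds of finite volume", GAFA 9 (1999).

[Lü1] W. Lück: "Approximating $L^2$-invariants by their finite-dimensional analogues", GAFA 4 (1994).

[Lü2] W. Lück: "$L^2$-invariants: theory and applications to geometry and K-theory", Springer, 2002.

[Mc] C. McMullen: "The Alexander polynomial of a 3-manifold and the Thurston norm on cohomology", Ann. Sci. École Norm. Sup. 35 (2002).

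[MP] W. Müller, J. Pfaff: "Analytic torsion and $L^2$-torsion of compact locally symmetric manifolds", J. Diff. Geom. 95 (2013).

[Pe] R. Penner: "Bounds on least dilatations", Proc. Amer. Math. Soc. 113 (1991).

[Wa] H.-C. Wang: "Topics on totally discontinuous groups", in Symmetric Spaces, Dekker, 1972.

[Yo] Y. Yomdin: "Volume growth and entropy", Israel J. Math. 57 (1987).
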